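\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{a4wide}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\defeq}{\coloneqq}
\newcommand{\Pe}{\mathcal P}
\newcommand{\calF}{\mathcal F}
\newcommand{\calN}{\mathcal N}
\newcommand{\calT}{\mathcal T}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\Hd}{\mathcal H^{n-1}}
\newcommand{\avg}[1]{\left\langle #1\right\rangle}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

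\title[Minimality of balls at every volume]{The liquid drop model with a Yukawa potential: minimality of balls at every volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We minimize the sum of the perimeter and a repulsive Yukawa interaction with screening rate $\alpha$ among subsets of $\R^3$ of given volume. We prove that (i) the ball is the unique minimizer at every volume if and only if $\alpha\geq(2\pi)^{1/3}$; (ii) for smaller $\alpha$ it is the unique minimizer up to an explicit volume, which is optimal at $\alpha=0$ and diverges at the critical rate; and (iii) the analogue of (i) holds for every nonnegative radial integrable kernel in every dimension $n\geq3$. These results come from a new isoperimetric inequality: among sets of given perimeter, balls maximize every radial nonlocal perimeter. In particular we obtain the sharp bound for the fractional perimeter in terms of the perimeter, which was open for $n\geq4$.
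\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the global minimizers of the energy
\[
\calF_\alpha(E)\defeq\Pe(E)+\int_E\int_E Y_\alpha(x-y)\dd x\dd y,\qquad Y_\alpha(h)\defeq\frac{e^{-\alpha|h|}}{|h|},
\]
among sets $E\subset\R^3$ of finite perimeter with $|E|=m$. Here $\Pe$ is De Giorgi's perimeter, $m>0$, and $\alpha\geq0$ is the screening rate. We write $B[m]$ for the ball of volume $m$, and we identify sets that differ by a null set.

The Yukawa kernel $Y_\alpha$ replaces the Coulomb kernel when a charged drop sits in a medium of mobile charges, such as an electrolyte or the electron gas of a neutron star crust. Balls have the least perimeter and the largest repulsive energy, so the two terms are in direct competition. For $\alpha=0$ one has Gamow's model of the nucleus (see \cite{CMT}), which was recently solved by Chodosh and Gianocca \cite{CG}. In our normalization they prove that $B[m]$ is the unique minimizer of $\calF_0$ for
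\begin{equation}\label{eqn:mbar}
m\leq\bar m\defeq\frac52\,\frac{2-2^{2/3}}{2^{2/3}-1}\approx1.756,
\end{equation}
and that there is no minimizer for $m>\bar m$.

With screening, the behavior depends on the position of $\alpha$ relative to
\[
\alpha_c\defeq(2\pi)^{1/3},
\]
the rate at which the repulsion cancels the surface tension of a flat interface. For $\alpha>\alpha_c$, Pegon \cite{Peg} showed that minimizers exist when $m$ is large, and Goldman, Merlet and Pegon \cite{GMP} showed that they are balls when $m$ is large (see \cite{MP} for the plane). These papers treat general classes of integrable kernels. Bronsard, DeMason and Topaloglu \cite{BDT} then proved that minimizers exist for every $m$ if $\alpha>\alpha_c$, and for every $\alpha$ if $m<\bar m$; see also \cite{CDR} for existence results in the generalized model. They also proved that the ball is the unique minimizer below a nonexplicit volume $m_0$ independent of $\alpha$, and that it is a \emph{local} minimizer at all volumes exactly when $\alpha\geq\alpha_c$. On the other hand, Bronsard, Merlet and Pegon \cite{BMP} found a subcritical rate for which some minimizers are not balls.

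These results leave open the shape of minimizers at intermediate volumes when $\alpha>\alpha_c$, and even their existence at general volumes when $\alpha=\alpha_c$. Our first theorem settles both questions.

\begin{theorem}\label{thm:yukawa}
Let $\alpha\geq\alpha_c$ and $m>0$. Every set $E\subset\R^3$ of finite perimeter with $|E|=m$ satisfies
\[
\calF_\alpha(E)-\calF_\alpha(B[m])\geq\Big(1-\frac{2\pi}{\alpha^3}\Big)\big(\Pe(E)-\Pe(B[m])\big),
\]
with equality only if $E$ is a ball. In particular $B[m]$ is the unique minimizer of $\calF_\alpha$, up to translations. If instead $\alpha<\alpha_c$, then $B[m]$ is not a minimizer for any sufficiently large $m$.
\end{theorem}

Below the critical rate we combine our method with the theorem of \cite{CG} and obtain an explicit range of volumes.

\begin{theorem}\label{thm:subcritical}
For $0\leq\alpha<\alpha_c$ define $\ell(\alpha)>0$ and $m_1(\alpha)$ by
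\[
\frac\pi4\int_0^{\ell(\alpha)}s^2(1+\alpha s)e^{-\alpha s}\dd s=1,\qquad m_1(\alpha)\defeq\frac{\pi}{12}\,\ell(\alpha)^3\,\bar m.
\]
If $0<m\leq m_1(\alpha)$, then $B[m]$ is the unique minimizer of $\calF_\alpha$, up to translations. The function $m_1$ is strictly increasing, $m_1(0)=\bar m$, and $m_1(\alpha)\to\infty$ as $\alpha\uparrow\alpha_c$.
\end{theorem}

Theorem~\ref{thm:yukawa} does not depend on the special form of the kernel, nor on the dimension. For a radial measurable $K\colon\R^n\to[0,\infty]$, set
\[
\calN_K(E)\defeq\int_E\int_EK(x-y)\dd x\dd y,\qquad\sigma_K\defeq\frac{\omega_{n-1}}{n\omega_n}\int_{\R^n}|h|K(h)\dd h,
\]
where $\omega_n$ is the volume of the unit ball of $\R^n$.

\begin{theorem}\label{thm:general}
Let $n\geq3$, and let $K\in L^1(\R^n)$ be radial, nonnegative and not almost everywhere zero.
\begin{enumerate}
\item[(i)] If $\sigma_K<\infty$, then every set $E$ of finite perimeter with $|E|=m>0$ satisfies
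\[
\calN_K(B[m])-\calN_K(E)\leq\sigma_K\big(\Pe(E)-\Pe(B[m])\big),
\]
with equality only if $E$ is a ball. Hence, if $\sigma_K\leq1$, balls are the only volume-constrained minimizers of $\Pe+\calN_K$, at every volume.
\item[(ii)] If $1<\sigma_K\leq\infty$, then $B[m]$ is not a volume-constrained minimizer of $\Pe+\calN_K$ for any sufficiently large $m$.
\end{enumerate}
\end{theorem}

All three theorems rest on an inequality in which the perimeter, rather than the volume, is prescribed. Let $\avg{\cdot}$ denote the mean over $e\in\Sph^{n-1}$, and define
\[
\calT_t(E)\defeq\avg{\,|E\setminus(E+te)|\,},\qquad t>0.
\]

\begin{theorem}\label{thm:translation}
Let $n\geq3$, let $E\subset\R^n$ have finite perimeter and $0<|E|<\infty$, and let $B_R$ be the ball with $\Pe(B_R)=\Pe(E)$. Then
\[
\calT_t(E)\leq\calT_t(B_R)\qquad\text{for every }t>0.
\]
If equality holds for some $t>0$, then $E$ is a ball.
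\end{theorem}

In $\R^3$, for $t\leq2R$, the inequality reads $\calT_t(E)\leq\frac t4\Pe(E)-\frac{\pi}{12}t^3$. The linear term is the classical bound, and the cubic term is what survives at the critical rate. For the nonlocal perimeter of a radial kernel we have
\begin{equation}\label{eqn:PK}
\Pe_K(E)\defeq\int_E\int_{E^c}K(x-y)\dd x\dd y=\int_{\R^n}K(h)\,\calT_{|h|}(E)\dd h,
\end{equation}
so the next statement follows at once.

\begin{corollary}\label{cor:nonlocal}
Let $n$, $E$ and $R$ be as in Theorem~\ref{thm:translation}, and let $K\geq0$ be radial with $0<\int_{\R^n}\min\{1,|h|\}K(h)\dd h<\infty$. Then $\Pe_K(E)\leq\Pe_K(B_R)$, with equality only if $E$ is a ball. In particular, for $0<s<1$ the fractional perimeter $\Pe_s$, given by $K(h)=|h|^{-n-s}$, satisfies
\begin{equation}\label{eqn:mazya}
\frac{\Pe_s(E)}{\Pe_s(B_1)}\leq\left(\frac{\Pe(E)}{\Pe(B_1)}\right)^{\frac{n-s}{n-1}}.
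\end{equation}
\end{corollary}

\begin{remark}[Comparison with previous literature]
Theorem~\ref{thm:yukawa} strengthens the existence statement of \cite[Theorem 1.1]{BDT}, and for $\alpha\geq\alpha_c$ it turns the local minimality of \cite[Theorem 1.5]{BDT} into global minimality. Theorems~\ref{thm:yukawa} and~\ref{thm:subcritical} together contain \cite[Theorems 1.2 and 1.3]{BDT}, with the optimal constant $m_0=\bar m$. That constant by itself is an easy consequence of \cite{CG} and the Riesz rearrangement inequality; the new point in Theorem~\ref{thm:subcritical} is the growth of $m_1$. For $n\geq3$, Theorem~\ref{thm:general} removes the large volume assumption from \cite{GMP} and includes the endpoint $\sigma_K=1$. It applies to the fundamental solution of $-\Delta+\alpha^2$, $\alpha>0$, in every dimension $n\geq3$, a case raised in \cite{BDT}. The plane is different: there, near the critical rate, large minimizers can approach annuli \cite{MNS}.

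The best constant in \eqref{eqn:mazya} was asked for by Maz'ya \cite[Problem 1]{Maz}, and the optimality of balls was conjectured by Di Castro, Novaga, Ruffini and Valdinoci \cite{DNRV}. The planar case is due to Frank and Ivanisvili (see the account in \cite{FLZ}) and, for $C^1$ domains, to Lin, Yang, Yang, Yuan and Zhang \cite{LYYYZ}. The case $n=3$ is due to Fan, Li and Zhang \cite{FLZ}, who record $n\geq4$ as open. Theirs is the closest result to Theorem~\ref{thm:translation} that we know of. Its proof applies H\"older's inequality to a power of the chord length, and so is tied to homogeneous kernels.
\end{remark}

\begin{remark}[Method]
We slice $E$ by parallel lines, as is usual for nonlocal perimeters \cite{Lud,MP}. To handle slices with many components we use their flat norm at a variable scale, that is, the minimum of the one-dimensional $L^1$--TV functional \cite{CE,MV}. A level set argument in the spirit of Talenti \cite{Tal} then bounds $|E\setminus(E+te)|$ by an expression that depends only on the distribution of the normals of $E$ (Section~\ref{sec:direction}). We average this bound over $e$ using spherical harmonics (Section~\ref{sec:average}). A quadratic inequality for the distribution of the normals is also a key step in \cite{FLZ}, though the inequality and the reduction to it are different.
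\end{remark}

\begin{remark}[The subcritical threshold]
For $0<\alpha<\alpha_c$ we do not determine the exact set of volumes at which the ball is a minimizer, and we do not claim that $m_1(\alpha)$ is optimal.
\end{remark}

\section{Notation and Preliminaries}\label{sec:prelim}

Throughout, $n\geq3$, and
\[
d\defeq n-1,\qquad r(x)\defeq\sqrt{1-x^2}.
\]
We denote by $\nu$ the outer normal on the reduced boundary $\partial^*E$, and refer to \cite{AFP,Mag} for the theory of sets of finite perimeter. Slicing a ball by lines gives
\begin{equation}\label{eqn:ball}
\calT_t(B_R)=2\omega_d\int_0^{t/2}(R^2-x^2)_+^{d/2}\dd x.
\end{equation}

Let $E$ have finite perimeter and $0<|E|<\infty$. For $e\in\Sph^{n-1}$ and $z\in e^\perp$ let $E_z\defeq\{x\in\R:z+xe\in E\}$. For almost every $z$, the slice $E_z$ is equivalent to a finite union of bounded nondegenerate intervals with disjoint closures. We call their number $N(E_z)$. By \cite[Theorem 3.103]{AFP},
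\begin{equation}\label{eqn:A}
A(e)\defeq\frac1{2\omega_d}\int_{\partial^*E}|\nu\cdot e|\dd\Hd=\frac1{\omega_d}\int_{e^\perp}N(E_z)\dd z>0.
\end{equation}
Since $\avg{|v\cdot e|}=2\omega_d/(n\omega_n)$ for every unit vector $v$, we have $\avg A=\Pe(E)/\Pe(B_1)$.

For a finite union of bounded intervals $I\subset\R$ and $s\geq0$, define
\[
F(s,I)\defeq\inf_J\Big\{\tfrac12|I\triangle J|+s\,N(J)\Big\},
\]
where $J$ ranges over finite unions of bounded intervals, including the empty set.

\begin{lemma}[Properties of $F$]\label{lem:flat}
Let $N=N(I)$, and let $x_1<\dots<x_{2N}$ be the endpoints of $I$.
\begin{enumerate}
\item[(i)] $|F(s,I)-F(s,I')|\leq\frac12|I\triangle I'|$, and $\frac12|I\setminus(I+2s)|\leq F(s,I)\leq\frac12|I|$.
\item[(ii)] With the minimum taken over all subsets $S=\{i_1<\dots<i_{2j}\}$ of $\{1,\dots,2N\}$ of even cardinality,
\begin{equation}\label{eqn:min_affine}
F(s,I)=\min_S\Big\{(N-j)s+\frac12\sum_{k=1}^j\big(x_{i_{2k}}-x_{i_{2k-1}}\big)\Big\}.
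\end{equation}
\item[(iii)] $F(\cdot,I)$ is concave and piecewise affine, with slopes in $\{0,\dots,N\}$, and $F(s,I)=Ns$ for small $s$.
\item[(iv)] $\min\{F(s,I),y\}\leq F(y,I)$ whenever $0<y\leq s$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first bound in (i) is the triangle inequality, and the last follows by taking $J=\emptyset$. For the middle one, note that for every $J$,
\[
2|I\setminus(I+2s)|=|I\triangle(I+2s)|\leq2|I\triangle J|+|J\triangle(J+2s)|\leq2|I\triangle J|+4sN(J).
\]
For (ii), suppose that an endpoint of $J$ is not an endpoint of $I$. Move it in the direction in which $|I\triangle J|$ decreases, until it meets an endpoint of $I$ or another endpoint of $J$. In the second case $N(J)$ drops by one. After finitely many steps all endpoints of $J$ are among the $x_i$. The remaining $x_i$ are then the endpoints of $I\triangle J$, and every subset of even cardinality arises in this way. This proves (ii), and (iii) follows. Finally, if the left slope of $F(\cdot,I)$ at $y$ is at least $1$, then $F(y,I)\geq y$ by concavity. Otherwise that slope is $0$, and $F(s,I)=F(y,I)$. This proves (iv).
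\end{proof}

For even $l\geq0$ let $\lambda_l\defeq l(l+d-1)$, and let $C_l$ be the Gegenbauer polynomial of degree $l$ associated with $\Sph^{n-1}$, normalized by $C_l(0)=1$. It is even and solves
\begin{equation}\label{eqn:gegenbauer}
(r^dC_l')'=-\lambda_l\,r^{d-2}C_l.
\end{equation}
The Funk--Hecke formula \cite[Theorem 3.4.1]{Gro} states that, for $g\in C([0,1])$, a spherical harmonic $Z$ of even degree $l$, and a unit vector $v$,
\begin{equation}\label{eqn:funk}
\avg{g(|v\cdot e|)Z(e)}=\kappa_{n,l}\,Z(v)\int_0^1g\,C_l\,r^{d-2}\dd x,
\end{equation}
where $\kappa_{n,l}$ depends only on $n$ and $l$. For $|\tau|<1$ we define
\[
k_l(\tau)\defeq\int_0^\tau C_l\,r^{d-2}\dd x,\qquad b(\tau)\defeq\frac{k_0(\tau)+d\,k_2(\tau)}{d+1},\qquad c(\tau)\defeq r(\tau)^d\int_0^\tau r^{-d-2}\dd x.
\]
Since $C_0=1$ and $C_2=1-(d+1)x^2$, for $0<\tau<1$ we have
\begin{equation}\label{eqn:identities}
k_2=\tau\,r(\tau)^d<b,\qquad\int_0^\tau r^d\dd x=\frac{d\,k_0+k_2}{d+1}=k_0+k_2-b.
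\end{equation}
The following bounds are proved in Appendix~\ref{sec:appendix}.

\begin{proposition}\label{prop:multipliers}
Let $l\geq2$ be even and $0<\tau<1$.
\begin{enumerate}
\item[(i)] If $n=3$ or $\tau^2\leq2/n$, then $k_l<b$.
\item[(ii)] If $n\geq4$, then $k_l<b+\frac{d-1}{2d}(c-b)$.
\end{enumerate}
\end{proposition}

\section{Translations in a fixed direction}\label{sec:direction}

In this section we bound $|E\setminus(E+te)|$ for a single direction $e$. We fix $e$ and a set $E$ of finite perimeter with $0<|E|<\infty$. Let $f_s(z)\defeq F(s,E_z)$, and for $s>0$ let $N_s(z)$ be the left derivative of $f_s(z)$ in $s$. Define $\rho(s)\geq0$ by
\[
\omega_d\,\rho(s)^d=\int_{e^\perp}N_s(z)\dd z.
\]
By Lemma~\ref{lem:flat}(iii), \eqref{eqn:A} and dominated convergence, $\rho$ is nonincreasing and left-continuous, and
\begin{equation}\label{eqn:rho}
\rho(0^+)=L\defeq A(e)^{1/d},\qquad\int_{e^\perp}f_s\dd z=\omega_d\int_0^s\rho^d\dd y.
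\end{equation}
For $q\geq0$ we also set
\[
M(q)\defeq\frac1{2\omega_d}\int_{\partial^*E}\max\big\{r(|\nu\cdot e|),\,q|\nu\cdot e|\big\}\dd\Hd.
\]
We estimate the total variation of $f_s$ first from above and then from below.

\begin{lemma}\label{lem:upper}
For every $s>0$ and $q\geq0$ we have $f_s\in BV(e^\perp)$ and
\[
|Df_s|(e^\perp)\leq\omega_d\big(M(q)-q\rho(s)^d\big).
\]
\end{lemma}

\begin{proof}
We claim that, for $0<s'<s$,
\begin{equation}\label{eqn:integrated}
\int_{s'}^s|Df_y|(e^\perp)\dd y+q\int_{e^\perp}(f_s-f_{s'})\dd z\leq(s-s')\,\omega_dM(q).
\end{equation}
Assume first that $E$ is a bounded open set whose boundary lies in finitely many hyperplanes, none of them parallel to $e$. Then $|E_z\triangle E_{z'}|\leq C|z-z'|$, so $(y,z)\mapsto f_y(z)$ is Lipschitz by Lemma~\ref{lem:flat}. Outside finitely many hyperplanes of $e^\perp$, the number $N(E_z)$ is locally constant and the endpoints $x_i(z)$ are locally affine. Thus, near almost every $(y,z)$, the function $f_y(z)$ agrees with one of the affine functions in \eqref{eqn:min_affine}. For the corresponding subset $S$,
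\[
|\nabla_zf_y|\leq\frac12\sum_{i\in S}|\nabla x_i|,\qquad\partial_yf_y=\frac12\sum_{i\notin S}1.
\]
Each endpoint occurs in exactly one of these sums, and therefore
\[
|\nabla_zf_y|+q\,\partial_yf_y\leq\frac12\sum_{i=1}^{2N(E_z)}\max\{|\nabla x_i|,q\}.
\]
On a face with normal $\nu$ we have $|\nabla x_i|=r(|\nu\cdot e|)/|\nu\cdot e|$ and $\dd z=|\nu\cdot e|\dd\Hd$. Integration gives \eqref{eqn:integrated}.

For general $E$, choose bounded polyhedral sets $E^k\to E$ in $L^1$ with $\Pe(E^k)\to\Pe(E)$ \cite[Remark 13.13]{Mag}. After small rotations, none of their faces is parallel to $e$. The quantities $M(q)$ converge by Reshetnyak's continuity theorem \cite[Theorem 2.39]{AFP}, and the functions $f_y$ converge in $L^1(e^\perp)$ for each $y$ by Lemma~\ref{lem:flat}(i). Lower semicontinuity of the variation and Fatou's lemma give \eqref{eqn:integrated} for $E$.

Finally, $y\mapsto f_y$ is continuous in $L^1(e^\perp)$, so $y\mapsto|Df_y|(e^\perp)$ is lower semicontinuous. Divide \eqref{eqn:integrated} by $s-s'$ and let $s'\uparrow s$.
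\end{proof}

\begin{lemma}\label{lem:lower}
For every $s>0$,
\[
|Df_s|(e^\perp)\geq d\,\omega_d\int_0^s\rho^{d-1}\dd y.
\]
If equality holds for some $s$, then $N(E_z)\leq1$ for almost every $z$, and $\{z:|E_z|>0\}$ is a ball of radius $L$ in $e^\perp$.
\end{lemma}

\begin{proof}
Let $v(y)\defeq|\{f_s>y\}|$ and $\mu(y)\defeq\omega_d\,\rho(y)^d\chi_{(0,s]}(y)$. The coarea formula and the isoperimetric inequality in $e^\perp$ give
\begin{equation}\label{eqn:coarea}
|Df_s|(e^\perp)\geq d\,\omega_d^{1/d}\int_0^\infty v^{1-1/d}\dd y.
\end{equation}
Both $v$ and $\mu$ are nonincreasing, and by \eqref{eqn:rho} they have the same integral. By Lemma~\ref{lem:flat}(iv), for every $y>0$,
\[
\int_0^yv=\int_{e^\perp}\min\{f_s,y\}\dd z\leq\int_{e^\perp}f_{\min\{y,s\}}\dd z=\int_0^y\mu.
\]
Hence, for $\kappa>0$, we have $\int_0^\infty(v-\kappa)_+=\sup_y\int_0^y(v-\kappa)\leq\int_0^\infty(\mu-\kappa)_+$. Equivalently,
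\begin{equation}\label{eqn:majorization}
\int_0^\infty\min\{v,\kappa\}\dd y\geq\int_0^\infty\min\{\mu,\kappa\}\dd y.
\end{equation}
Since $x^{1-1/d}=\frac{d-1}{d^2}\int_0^\infty\min\{x,\kappa\}\kappa^{-1-1/d}\dd\kappa$, it follows that $\int v^{1-1/d}\geq\int\mu^{1-1/d}$. Together with \eqref{eqn:coarea}, this is the asserted inequality.

In case of equality, \eqref{eqn:majorization} is an equality for all $\kappa$, so $v$ and $\mu$ have the same essential supremum. This means that $|\{z:N(E_z)\geq1\}|=\int N(E_z)\dd z=\omega_dL^d$, whence $N(E_z)\leq1$ almost everywhere. Equality in \eqref{eqn:coarea} shows that $\{f_s>y\}$ is a ball or a null set for almost every $y$. These sets increase to $\{z:|E_z|>0\}$ as $y\downarrow0$, so the latter is a ball too.
\end{proof}

We now integrate these estimates against a weight chosen so that nothing is lost when $E=B_1$. Fix $\tau\in(0,1)$, write $r_\tau\defeq r(\tau)$, and let $k_l$, $b$, $c$ stand for their values at $\tau$. Define
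\[
\xi(y)\defeq\frac{y^d-r_\tau^d}{d\,y^{d-1}},\qquad\eta(a)\defeq\xi'(r(a))=\frac1d+\frac{d-1}d\,\frac{r_\tau^d}{r(a)^d}>0,
\]
and, for $x\in[0,1]$,
\begin{equation}\label{eqn:p}
p(x)\defeq\int_0^\tau\Big(\max\Big\{\frac{a\,r(x)}{r(a)},\,x\Big\}-r(a)^d\,x\Big)\eta(a)\dd a.
\end{equation}

\begin{lemma}\label{lem:p}
We have $c>b$ and $p(x)\geq(c-b)x$. The function $p$ is $C^1$ and piecewise $C^2$ on $[0,1]$, with
\begin{equation}\label{eqn:p_ode}
p'(0)=-b,\qquad p''=r_\tau^d\,r^{-d-2}\chi_{(0,\tau)},\qquad r^2p''-d\,x\,p'+d\,p=\chi_{(0,\tau)}.
\end{equation}
\end{lemma}

\begin{proof}
Write $p(x)=\gamma(x)+x\int_0^\tau(1-r^d)\eta\dd a$, where
\[
\gamma(x)\defeq\int_0^\tau\Big(\frac{a\,r(x)}{r(a)}-x\Big)_+\eta(a)\dd a\geq0.
\]
The integrand is positive exactly when $a>x$. So $\gamma=0$ on $[\tau,1]$, while on $[0,\tau]$, with $r=r(x)$,
\[
\gamma=r\,\xi(r)-x\int_x^\tau\eta\dd a,\qquad\gamma'=-\frac xr\,\xi(r)-\int_x^\tau\eta\dd a,\qquad\gamma''=\frac{\xi'(r)-\xi(r)/r}{r^2}=\frac{r_\tau^d}{r^{d+2}}.
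\]
In particular $\gamma(\tau)=\gamma'(\tau)=0$, and on $(0,\tau)$ we have $r^2\gamma''+d(\gamma-x\gamma')=r_\tau^d/r^d+d\,\xi(r)/r=1$. Moreover, using \eqref{eqn:identities},
\[
\int_0^\tau\eta\dd a=-\gamma'(0)=\int_0^\tau\gamma''\dd x=c,\qquad\int_0^\tau r^d\eta\dd a=\frac1d\int_0^\tau r^d\dd a+\frac{d-1}d\,k_2=b.
\]
Thus $c>b$ and $p=\gamma+(c-b)x$, and all the claims follow.
\end{proof}

\begin{proposition}\label{prop:direction}
Let $Q(e)\defeq\frac1{2\omega_d}\int_{\partial^*E}p(|\nu\cdot e|)\dd\Hd$. Then
\begin{equation}\label{eqn:direction}
\frac{|E\setminus(E+2\tau e)|}{2\omega_d}\leq k_2\,A(e)+A(e)^{1/d}Q(e).
\end{equation}
If equality holds, then $N(E_z)\leq1$ for almost every $z$, and $\{z:|E_z|>0\}$ is a ball of radius $A(e)^{1/d}$ in $e^\perp$.
\end{proposition}

\begin{proof}
For $a\in(0,\tau)$ let $s(a)\defeq\sup\{s\in(0,\tau]:\rho(s)>L\,r(a)\}$. Then $s(a)>0$ by \eqref{eqn:rho}, and $\rho(s(a))\geq L\,r(a)$ by left-continuity. Lemmas~\ref{lem:upper} and~\ref{lem:lower}, with $s=s(a)$ and $q=r(a)/a$, give
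\begin{equation}\label{eqn:each_a}
d\int_0^\tau\rho^{d-1}\chi_{\{\rho>L\,r(a)\}}\dd y\leq M\Big(\frac{r(a)}a\Big)-\frac{r(a)}a\,r(a)^dA(e).
\end{equation}
Multiply by $L\,\eta(a)\,a/r(a)$ and integrate over $a\in(0,\tau)$. By \eqref{eqn:A} and \eqref{eqn:p}, the right-hand side becomes $L\,Q(e)$. On the left we substitute $r=r(a)$ and use $\rho\leq L$, which gives
\[
\int_0^\tau\chi_{\{\rho>L\,r(a)\}}\,\eta(a)\frac a{r(a)}\dd a=\int_{r_\tau}^1\chi_{\{r<\rho/L\}}\,\xi'(r)\dd r=\xi(\rho/L)_+.
\]
Since $d\,L\,\rho^{d-1}\xi(\rho/L)_+=(\rho^d-L^dr_\tau^d)_+$, we obtain
\[
\int_0^\tau\rho^d\dd y-k_2\,A(e)\leq\int_0^\tau(\rho^d-L^dr_\tau^d)_+\dd y\leq L\,Q(e).
\]
By Lemma~\ref{lem:flat}(i) and \eqref{eqn:rho}, the left-hand side of \eqref{eqn:direction} is at most $\int_0^\tau\rho^d\dd y$. This proves \eqref{eqn:direction}. If equality holds there, then it holds in \eqref{eqn:each_a} for almost every $a$, and hence in Lemma~\ref{lem:lower} for $s=s(a)$.
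\end{proof}

\section{Maximality of balls at fixed perimeter}\label{sec:average}

In this section we prove Theorem~\ref{thm:translation}. By scaling we may assume that $R=1$, so that $\avg A=1$. We keep $\tau\in(0,1)$ and the notation of Section~\ref{sec:direction}. The functions $A$ and $Q$ are continuous, even and nonnegative on $\Sph^{n-1}$. Let $A_l$ and $Q_l$ be their projections onto the spherical harmonics of degree $l$, which vanish for odd $l$.

\begin{lemma}\label{lem:harmonics}
For every even $l\geq0$ we have $Q_l=(k_l-b)A_l$.
\end{lemma}

\begin{proof}
Let $g$ be $C^1$ and piecewise $C^2$ on $[0,1]$. Integrating by parts twice, and using \eqref{eqn:gegenbauer}, $C_l(0)=1$ and $C_l'(0)=0$, we find
\[
(d-\lambda_l)\int_0^1g\,C_l\,r^{d-2}\dd x=g'(0)+\int_0^1\big(r^2g''-d\,x\,g'+d\,g\big)C_l\,r^{d-2}\dd x.
\]
The right-hand side equals $1$ for $g(x)=x$, and it equals $k_l-b$ for $g=p$ by \eqref{eqn:p_ode}. By \eqref{eqn:funk} and Fubini's theorem, $\avg{QZ}=(k_l-b)\avg{AZ}$ for every spherical harmonic $Z$ of degree $l$.
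\end{proof}

Set
\[
u\defeq A-1,\qquad\delta\defeq1+\frac ud-A^{1/d}.
\]
By concavity, $\delta\geq0$. This is all that we need when $n=3$. In higher dimensions we also use the following lower bound.

\begin{lemma}\label{lem:gain}
If $n\geq4$ and $\tau^2>2/n$, then $\delta\,Q\geq\frac{d-1}{2d^2}(c-b)\,u^2$.
\end{lemma}

\begin{proof}
Taylor's formula gives
\[
\delta=\frac{d-1}{d^2}\,u^2\int_0^1(1-y)(1+yu)^{1/d-2}\dd y.
\]
If $u\leq0$, the integral is at least $1/2$. If $u>0$, it is at least
\[
\int_0^1\frac{1-y}{(1+yu)^2}\dd y=\int_0^1\frac y{1+yu}\dd y\geq\frac1{2A}.
\]
So it suffices to show that $Q\geq(c-b)\max\{1,A\}$. The bound $Q\geq(c-b)A$ follows from Lemma~\ref{lem:p}.

For the other bound, let $x_0\defeq n^{-1/2}<\tau$. The sequence $(1-1/n)^{-(n+1)/2}$ is decreasing, so for $n\geq4$ it is at most $(4/3)^{5/2}<2.1$. As $r(x)^{-d-2}=(1-x^2)^{-(n+1)/2}$ is convex in $x^2$, it is at most $1+1.1\,(x/x_0)^2$ on $[0,x_0]$. Hence
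\[
\int_0^{x_0}r^{-d-2}\dd x\leq\Big(1+\frac{1.1}3\Big)x_0<\sqrt2\,x_0<\tau.
\]
By \eqref{eqn:p_ode} and \eqref{eqn:identities}, $p'\leq-b+\tau r_\tau^d<0$ on $[0,x_0]$. Together with $p(x)\geq(c-b)x$, this gives $p\geq(c-b)x_0$ on all of $[0,1]$. Finally, for a unit vector $v$,
\[
\frac{2\omega_d}{\Pe(E)}=\avg{|v\cdot e|}\leq\avg{(v\cdot e)^2}^{1/2}=x_0,
\]
and therefore $Q\geq c-b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:translation}]
If $t\geq2$, the isoperimetric inequality gives $\calT_t(E)\leq|E|\leq|B_1|=\calT_t(B_1)$, with equality only for balls. So let $t=2\tau$ with $\tau\in(0,1)$.

\medskip
\textit{Step one: the inequality.} By Lemma~\ref{lem:harmonics} and Parseval's identity,
\[
\avg{A^{1/d}Q}=\avg Q+\frac1d\avg{uQ}-\avg{\delta Q}=k_0-b+\frac1d\sum_l(k_l-b)\avg{A_l^2}-\avg{\delta Q},
\]
where the sum runs over even $l\geq2$. Put $\beta\defeq b$ if $n=3$ or $\tau^2\leq2/n$, and $\beta\defeq b+\frac{d-1}{2d}(c-b)$ otherwise. In both cases
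\[
\avg{\delta Q}\geq\frac{\beta-b}d\avg{u^2}=\frac{\beta-b}d\sum_l\avg{A_l^2},
\]
trivially in the first case and by Lemma~\ref{lem:gain} in the second. By \eqref{eqn:ball} and \eqref{eqn:identities}, $k_2+k_0-b=\calT_t(B_1)/(2\omega_d)$. Averaging \eqref{eqn:direction} over $e$ thus yields
\begin{equation}\label{eqn:final}
\frac{\calT_t(E)}{2\omega_d}\leq\frac{\calT_t(B_1)}{2\omega_d}-\frac1d\sum_l(\beta-k_l)\avg{A_l^2}.
\end{equation}
Every coefficient $\beta-k_l$ is positive by Proposition~\ref{prop:multipliers}, so $\calT_t(E)\leq\calT_t(B_1)$.

\medskip
\textit{Step two: the equality case.} Suppose that $\calT_t(E)=\calT_t(B_1)$. Then \eqref{eqn:final} forces $A\equiv1$. Moreover \eqref{eqn:direction} is an equality for almost every $e$, and hence for every $e$ by continuity. By Proposition~\ref{prop:direction}, for every $e$ the set $\{z:|E_z|>0\}$ is a unit ball of $e^\perp$, and almost every nonempty slice is an interval.

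Let $H$ be the closed convex hull of the support of the measure $\chi_E\dd x$. Then $H$ is compact, and its projection onto every hyperplane is a closed unit ball. If $h_H$ is its support function, the function $v\mapsto h_H(v)-|v|$ is therefore linear on every hyperplane through the origin. Since $n\geq3$, any two vectors lie in such a hyperplane, so this function is linear on $\R^n$. Thus $H$ is a unit ball, and after a translation $E\subset B_1$.

Because the slices are intervals,
\[
|E\setminus(E+te)|=\int_{e^\perp}\min\{|E_z|,t\}\dd z\leq\int_{e^\perp}\min\{|(B_1)_z|,t\}\dd z=\calT_t(B_1).
\]
The means of the two sides agree, so by continuity equality holds for every $e$. Hence $E_z=(B_1)_z$ for almost every $z$ with $|z|>r_\tau$. Letting $e$ vary, we see that $E$ contains the shell $\{r_\tau<|x|<1\}$. Then $\Pe(E)=\Pe(B_1)+\Pe(B_1\setminus E)$, and since $\Pe(E)=\Pe(B_1)$ we conclude that $E=B_1$.
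\end{proof}

\section{Minimality of balls at fixed volume}\label{sec:min_balls}

In this section we deduce Theorems~\ref{thm:general}, \ref{thm:yukawa} and~\ref{thm:subcritical}, in this order. For $K\in L^1(\R^n)$ we have
\begin{equation}\label{eqn:NP}
\calN_K(E)=\|K\|_{L^1}|E|-\Pe_K(E).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Write $B[m]=B_\varrho$.

(i) Let $\Pe(E)=\Pe(B_R)$, so that $R\geq\varrho$ by the isoperimetric inequality. Since $d\geq2$, the function $y\mapsto y^d-(y^2-x^2)_+^{d/2}$ is nondecreasing on $(0,\infty)$ for each $x$. Hence \eqref{eqn:ball} gives
\[
\calT_t(B_R)-\calT_t(B_\varrho)\leq\omega_d\,t\,(R^d-\varrho^d)=\frac{\omega_d}{n\omega_n}\,t\,\big(\Pe(E)-\Pe(B_\varrho)\big).
\]
By \eqref{eqn:NP}, Corollary~\ref{cor:nonlocal} and \eqref{eqn:PK},
\[
\calN_K(B_\varrho)-\calN_K(E)=\Pe_K(E)-\Pe_K(B_\varrho)\leq\Pe_K(B_R)-\Pe_K(B_\varrho)\leq\sigma_K\big(\Pe(E)-\Pe(B_\varrho)\big).
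\]
The first inequality is strict unless $E$ is a ball.

(ii) We compare $B_\varrho$ with two balls of radius $\varrho'\defeq2^{-1/n}\varrho$. By \eqref{eqn:ball},
\[
2\calT_t(B_{\varrho'})-\calT_t(B_\varrho)=2\omega_d\,\varrho^n\int_{t/(2\varrho)}^{t/(2\varrho')}(1-x^2)_+^{d/2}\dd x\geq0,
\]
and after division by $\varrho^d$ this tends to $(2^{1/n}-1)\omega_d\,t$ as $\varrho\to\infty$. Fatou's lemma and $\sigma_K>1$ give
\[
\liminf_{\varrho\to\infty}\frac{2\Pe_K(B_{\varrho'})-\Pe_K(B_\varrho)}{\Pe(B_\varrho)}\geq(2^{1/n}-1)\sigma_K>2^{1/n}-1=\frac{2\Pe(B_{\varrho'})-\Pe(B_\varrho)}{\Pe(B_\varrho)}.
\]
By \eqref{eqn:NP}, $2(\Pe+\calN_K)(B_{\varrho'})<(\Pe+\calN_K)(B_\varrho)$ for all large $\varrho$. Since $K\in L^1$, the interaction between two balls tends to zero as they move apart. So two distant copies of $B_{\varrho'}$ have less energy than $B_\varrho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:yukawa}]
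For $\alpha>0$ the kernel $Y_\alpha$ is integrable on $\R^3$, and
\[
\sigma_{Y_\alpha}=\frac14\int_{\R^3}e^{-\alpha|h|}\dd h=\frac{2\pi}{\alpha^3}.
\]
So Theorem~\ref{thm:general} applies. For $\alpha=0$ the last assertion is contained in \cite{CG}.
\end{proof}

For Theorem~\ref{thm:subcritical} we use \cite[Theorem 1.1]{CG}, which states that balls are the unique minimizers of $\Pe+\frac12\calN_{Y_0}$ at every volume $V\leq2\bar m$. By scaling, for $\kappa>0$,
\begin{equation}\label{eqn:CG}
B[m]\text{ is the unique minimizer of }\Pe+\kappa\,\calN_{Y_0}\text{, up to translations, if }\kappa m\leq\bar m.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:subcritical}]
Let $\psi(s)\defeq(1+\alpha s)e^{-\alpha s}$. For $\alpha>0$ it is strictly decreasing in $s$ and in $\alpha$, and $\frac\pi4\int_0^\infty s^2\psi\dd s=2\pi/\alpha^3$. It follows that $\ell=\ell(\alpha)$ is well defined for $\alpha<\alpha_c$, is strictly increasing, and diverges as $\alpha\uparrow\alpha_c$. Also $\ell(0)^3=12/\pi$. This gives the properties of $m_1$, and for $\alpha=0$ the theorem is \eqref{eqn:CG}.

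Now let $\alpha>0$. Since $Y_\alpha(h)=\int_{|h|}^\infty\psi(s)s^{-2}\dd s$, we can write $Y_\alpha=K+\psi(\ell)Y_0-W$, where
\[
K(h)\defeq\int_{|h|}^\infty\big(\psi(s)-\psi(\ell)\big)_+\frac{\dd s}{s^2},\qquad W(h)\defeq\int_{|h|}^\infty\big(\psi(\ell)-\psi(s)\big)_+\frac{\dd s}{s^2}.
\]
Both kernels are radial, nonincreasing, and lie between $0$ and $Y_0$, and $K$ has compact support. By Fubini's theorem and the definition of $\ell$,
\[
\sigma_K=\frac\pi4\int_0^\ell s^2\big(\psi(s)-\psi(\ell)\big)\dd s=1-\theta,\qquad\theta\defeq\frac\pi{12}\,\ell^3\psi(\ell)>0.
\]
Consequently
\[
\calF_\alpha=\big(\sigma_K\Pe+\calN_K\big)+\theta\Big(\Pe+\frac{12}{\pi\ell^3}\,\calN_{Y_0}\Big)-\calN_W.
\]
Among sets of volume $m$, the ball minimizes the first term by Theorem~\ref{thm:general}(i), and it minimizes $-\calN_W$ by the Riesz rearrangement inequality \cite[Theorem 3.7]{LL}. If $m\leq m_1(\alpha)$, it is the unique minimizer of the second term by \eqref{eqn:CG}.
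\end{proof}

\appendix
\section{Bounds on the multipliers \texorpdfstring{$k_l$}{kl}}\label{sec:appendix}

Here we prove Proposition~\ref{prop:multipliers}. We now regard $k_l$, $b$, $c$ and $r$ as functions of $\tau$, and introduce the operators
\[
\calL g\defeq r^d\big(r^{2-d}g'\big)'=r^2g''+(d-2)\tau g',\qquad\calM g\defeq2r^2g'+(d-1)\tau g.
\]
The functions $k_l$, $b$ and $c$ are odd and analytic on $(-1,1)$, with derivative $1$ at the origin. From \eqref{eqn:gegenbauer} and from the identity $r^2c'=1-d\tau c$ we get
\[
\calL k_l=-\lambda_lk_l,\qquad\calL c=-d\,c,\qquad\text{where }\lambda_0=0,\quad\lambda_2=2(d+1).
\]
If $g_1,g_2$ are positive on $(0,1)$, vanish at $0$, and satisfy $\calL g_i=-\kappa_ig_i$, then
\[
\big(r^{2-d}(g_1'g_2-g_1g_2')\big)'=(\kappa_2-\kappa_1)\,r^{-d}g_1g_2.
\]
Therefore
\begin{equation}\label{eqn:ratios}
k_0/c\quad\text{and}\quad c/k_2\quad\text{are increasing on }(0,1),\text{ and tend to }1\text{ as }\tau\to0.
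\end{equation}
The next lemma is a form of Sonin's classical argument (cf.\ \cite[Section 7.31]{Sze}).

\begin{lemma}\label{lem:sonin}
Let $\beta$ be odd and analytic on $(-1,1)$ and positive on $(0,1)$, with $\beta'(0)=1$. Suppose that $V\defeq-\calL\beta/\beta$ is nonincreasing on $[0,1)$ with $V(0)<\lambda_2$, and that $\calM\beta\geq0$ on $[0,\tau_1]$ for some $\tau_1<1$. Then $|k_l|<\beta$ on $(0,\tau_1]$ for every even $l\geq2$.
\end{lemma}

\begin{proof}
The quotient $\zeta\defeq k_l/\beta$ is even and analytic near $0$, with $\zeta(0)=1$, and it solves
\[
r^2\zeta''+\Big(\frac{2r^2\beta'}\beta+(d-2)\tau\Big)\zeta'+(\lambda_l-V)\zeta=0.
\]
Here $\lambda_l-V>0$. The function $\Sigma\defeq\zeta^2+r^2(\zeta')^2/(\lambda_l-V)$ satisfies $\Sigma(0)=1$ and
\[
\Sigma'=-\frac{2(\zeta')^2}{\lambda_l-V}\,\frac{\calM\beta}\beta+\frac{r^2(\zeta')^2\,V'}{(\lambda_l-V)^2}\leq0\qquad\text{on }(0,\tau_1].
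\]
Near $0$ we have $\calM\beta>0$, and by the equation $\zeta$ is not constant on any interval $(0,\varepsilon)$. Hence $\zeta^2\leq\Sigma<1$ on $(0,\tau_1]$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:multipliers}]
Write $y\defeq\tau^2$.

(i) Take $\beta=b$. Then $V=2d(d+1)/(d+k_0/k_2)$, which is nonincreasing by \eqref{eqn:ratios}, and $V(0)=2d<\lambda_2$. Since $b'=r^{d-2}(1-dy)$ and $b\geq\tau r^d$,
\[
\calM b=2r^d(1-dy)+(d-1)\tau b\geq r^d(2-ny),
\]
which is nonnegative for $y\leq2/n$. If $n=3$, then $b=\tau-\frac23\tau^3$ and $\calM b=2-5y+\frac{10}3y^2$, which is positive for all $y$. In both cases Lemma~\ref{lem:sonin} applies.

(ii) Now $d\geq3$. Take
\[
\beta=b+\frac{d-1}{2d}(c-b)=\frac{k_0+d\,k_2+(d-1)c}{2d},\qquad\text{so that}\qquad V=d\,\frac{\lambda_2\,k_2/c+d-1}{k_0/c+d\,k_2/c+d-1}.
\]
This expression is decreasing in $k_0/c$, and it is increasing in $k_2/c$ because $\lambda_2>d$. By \eqref{eqn:ratios}, $V$ is nonincreasing, and $V(0)=(3d+1)/2<\lambda_2$. It remains to check that $\calM\beta\geq0$ on $[0,1)$. We have
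\[
\calM k_0=2r^d+(d-1)\tau k_0,\qquad\calM k_2=r^d\big(2-(d+3)y\big),\qquad\calM c=2-(d+1)\tau c.
\]
Since $k_0\geq c$, it follows that
\begin{equation}\label{eqn:Mbeta}
2d\,\calM\beta\geq(d-1)(2-d\tau c)-(1-y)^{d/2}\big(d(d+3)y-2d-2\big).
\end{equation}

To bound the first term, write $r^{-d}=\sum_{j\geq0}a_jy^j$. Then $a_0=1$, $a_j>0$, and $a_2\geq a_1^2/2$. Differentiating this series in $y$ and integrating the result in $\tau$ gives
\[
d\tau c\,r^{-d}=d\tau\int_0^\tau r^{-d-2}\dd x=\sum_{j\geq1}\frac{2j}{2j-1}\,a_jy^j.
\]
As $2j/(2j-1)\leq4/3$ for $j\geq2$, we obtain
\[
\Big(\frac32-d\tau c\Big)r^{-d}\geq\frac32-\frac{a_1y}2+\frac{(a_1y)^2}{12}>0.
\]
So the first term in \eqref{eqn:Mbeta} is at least $(d-1)/2$.

The subtracted term in \eqref{eqn:Mbeta} attains its maximum at $1-y=\frac{d-1}{d+3}$, where it equals $2(d-1)\big(\frac{d-1}{d+3}\big)^{d/2}$. The inequality $\log\frac{1+x}{1-x}\geq2x$, with $x=2/(d+1)$, gives
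\[
\Big(\frac{d+3}{d-1}\Big)^{d/2}\geq e^{2d/(d+1)}\geq e^{3/2}>4.
\]
Thus the subtracted term is less than $(d-1)/2$. Hence $\calM\beta>0$ on $[0,1)$, and Lemma~\ref{lem:sonin} applies.
\end{proof}

\end{document}
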